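\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{MainCorollary}{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\hgt}{\mathrm{ht}}

\title[Random representations in finite classical groups]{Howe duality and random representations of free and surface groups in finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

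\begin{document}

\begin{abstract}
Let $\gamma$ be an element of a free group, or of a closed orientable surface group of genus at least two, which is not a proper power. Let $\varphi$ be a uniformly random homomorphism from this group to a finite classical group. We prove that an irreducible character $\chi$ of bounded level has expected value $O(1/\chi(1))$ at $\varphi(\gamma)$. The exponent is optimal. For free groups and $\GL_N(q)$, this is the gap predicted by a conjecture of Ernst-West, Puder, Seidel and Shomroni. For surface groups, it gives the analogue for finite classical groups of the Magee--Puder theorem on random covering surfaces. The proof combines an orbit count for tensor powers of the oscillator representation with a new inequality for integrals of characters, valid in every compact group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finitely generated group, $G$ a finite group, and $\varphi$ a uniformly random element of $\Hom(\Gamma,G)$. The distribution of $\varphi(\gamma)$, for $\gamma\in\Gamma$, is determined by its Fourier coefficients
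$$\E_\gamma[\chi]=\E\big[\chi(\varphi(\gamma))\big],\qquad \chi\in\widehat G .$$
The aim of this paper is to find the rate at which these coefficients must decay when $\Gamma$ is a free group or a surface group, $G$ is a finite classical group of large rank, and $\chi$ is small. We call $\gamma$ a \emph{non-power} if $\gamma\ne1$ and $\gamma$ is not an $n$th power for any $n\geq2$.

For free groups, the problem was first studied by D.~Ernst-West, D.~Puder and M.~Seidel \cite{EPS}. They showed that if $\gamma$ is a non-power, then $\E_\gamma[\chi]=O(q^{-N})$ for every non-trivial stable irreducible character $\chi$ of $\GL_N(q)$. Such a character has degree of order $q^{\ell N}$, where $\ell$ can be any positive integer. In an appendix to \cite{PS}, the same authors and Y.~Shomroni conjectured that the best exponent $\beta$ in a bound $O(\chi(1)^{-\beta})$ for all stable $\chi$ is an invariant of $\gamma$ called its stable $q$-primitivity rank. Shomroni and N.~Ta~Shma \cite{ST} then proved that this invariant is at least $1$ for non-powers. The predicted bound is therefore $O(1/\chi(1))$. For symmetric groups, the corresponding bound is a theorem of E.~Cassidy \cite{Cas1}. For the compact unitary groups, M.~Magee and M.~de~la~Salle \cite{MdlS} obtained the exponent $1/6$, which Ta~Shma improved to $1$ (see \cite{TS, PS}).

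Less is known for surface groups. Magee and Puder \cite{MP} proved that the image of a non-power in the symmetric group $S_N$ has $1+O(1/N)$ fixed points on average. Cassidy \cite{Cas2} has recently studied this problem through the stable characters of $S_N$. Traces in the compact unitary groups were treated by Magee \cite{Mag} and A.~Dahlqvist \cite{Dah}. For finite classical groups, M.~Liebeck and A.~Shalev \cite{LS05} counted the homomorphisms, but we know of no earlier result on the limiting behavior of $\varphi(\gamma)$ for general $\gamma$.

\vspace{2mm}

In the present paper, we treat both kinds of $\Gamma$ and all types of classical groups by one method. We first fix some notation. A \emph{classical group} will mean one of
$$\GL_N(q),\quad \SL_N(q),\quad \GU_N(q),\quad \SU_N(q),\quad \Sp_N(q),\quad \Omega^{\epsilon}_N(q).$$
Here $q$ is any prime power and $N\ge30$ is the dimension of the natural module. (In the last case, $N$ is even if $q$ is.) The \emph{level} $\ell(\chi)$ of an irreducible character is the least number of oscillator representations whose tensor product contains it, up to a linear character (Definition \ref{LevelDefn}). We write $\Gamma_g$ for the fundamental group of the closed orientable surface of genus $g$.

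\begin{MainTheorem}\label{Main}
Let $\Gamma$ be a free group of finite rank, or $\Gamma=\Gamma_g$ with $g\geq2$, and let $\gamma\in\Gamma$ be a non-power.
\begin{enumerate}
\item There is a constant $C$, depending only on $(\Gamma,\gamma)$, such that for every classical group $G$ and every $\chi\in\widehat G$,
$$\big|\E_\gamma[\chi]\big|\leq \frac{q^{C\ell(\chi)^2}}{\chi(1)} .$$
\item For every $\varepsilon>0$ there is a $\delta>0$, depending only on $(\Gamma,\gamma)$ and $\varepsilon$, such that for every classical group $G$ and every $\chi\in\widehat G$ with $\chi(1)\leq|G|^\delta$,
$$\big|\E_\gamma[\chi]\big|\leq\chi(1)^{-1+\varepsilon}.$$
\end{enumerate}
\end{MainTheorem}

\noindent{\bf Remark:} For fixed $q$ and bounded level, part (1) is the predicted bound $O(1/\chi(1))$. Part (2) allows the level to grow linearly with $N$. The exponent $1$ cannot be improved in any non-abelian free group or in any genus (see Subsection \ref{ProofSubsect}). For each non-primitive non-power in two letters, it is the exact exponent for $\GL_N(q)$. We do not determine the exact exponent of an individual word in more letters, so the conjecture of \cite{PS} is not settled in full.

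\vspace{2mm}

As an application, we find the limiting statistics of the fixed vectors of $\varphi(\gamma)$. Proposition \ref{FixProp} does this for all classical groups. For general linear groups, it gives the following.

\begin{MainCorollary}\label{FixCor}
Let $\gamma=\gamma_0^n\in\Gamma_g$, where $g\ge2$, $n\geq1$ and $\gamma_0$ is a non-power. Fix $q$, let $G=\GL_N(q)$, and let $N\to\infty$. Then the expected number of vectors fixed by $\varphi(\gamma)$ tends to the number of monic divisors of $x^n-1$ in $\F_q[x]$. If $n=1$, the probability that the fixed space of $\varphi(\gamma)$ has dimension $j$ tends to
$$q^{-j^2}\prod_{i=1}^j(1-q^{-i})^{-2}\prod_{i\geq1}(1-q^{-i}).$$
\end{MainCorollary}

One step of our method is related to S.~Kriz's computation of Howe duality over finite fields \cite{Kriz}. In that work, irreducible representations are located inside tensor powers of the oscillator representation. The morphisms between these tensor powers are described in an interpolated category, where they do not depend on the rank. Returning to an actual group can only collapse morphisms, and this is what carries information beyond the stable range. We use a similarly rank-independent orbit count, given by Witt's theorem, to bound all tensor product multiplicities in terms of levels alone, for every $N$. Since we only need upper bounds, we do not use the description in \cite{Kriz} of the resulting cancellations.

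The new ingredient is an inequality which turns bounds on multiplicities into decay. Its simplest case says that for \emph{any} compact group, any irreducible character $\chi$, and any cyclically reduced non-power $w$,
\begin{equation}\label{IntroIneq}
\big|\E_w[\chi]\big|\leq\frac1{\chi(1)}\prod_y\big\langle\chi^{L_y^+}\overline\chi^{L_y^-},1\big\rangle ,
\end{equation}
where $L_y^\pm$ counts the occurrences of $y^{\pm1}$ in $w$. The proof uses the stackings of L.~Louder and H.~Wilton \cite{LW}. Stackings and related structures also underlie \cite{Cas1,MdlS,ST,TS}, where they give combinatorial estimates for particular families of groups. Here they serve instead to write the integral in terms of products of operators whose norms can be bounded directly.

\vspace{2mm}

The paper is organized as follows. Section \ref{BackgroundSect} recalls levels, stackings and some facts about surfaces. Section \ref{StatementSect} states our inequalities for arbitrary groups. In Section \ref{InterpolationSect}, we combine them with the orbit count to prove Theorem \ref{Main} and Corollary \ref{FixCor}. The inequalities themselves are proved in Section \ref{IntegralSect}. Appendix \ref{Dictionary} translates our results into the notation of \cite{PS} and compares them with the case of symmetric groups.

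\section{Background}\label{BackgroundSect}

For class functions on a finite or compact group $G$, we write $\langle f,f'\rangle$ for the average of $f\overline{f'}$. For finite $G$, put
$$\zeta_G(s)=\sum_{\rho\in\widehat G}\rho(1)^{-s}.$$

\subsection{Oscillator characters and level}

Let $G$ be a classical group with natural module $V=K^N$. Thus $K=\F_{q^2}$ in the unitary cases and $K=\F_q$ otherwise. For $z\in G$, put $d(z)=\dim_K\ker(z-1)$, and let $\pi(z)=|K|^{d(z)}$ be the permutation character on $V$. Define
$$\Theta(z)=\begin{cases}
q^{d(z)} & \text{for }\GL,\ \SL,\\
(-1)^N(-q)^{d(z)} & \text{for }\GU,\ \SU,\\
\omega(z)+\omega'(z) & \text{for }\Sp,\ q\text{ odd},\\
q^{d(z)}+(-1)^N(-q)^{d(z)} & \text{for }\Sp,\ q\text{ even, and for }\Omega .
\end{cases}$$
Here $\omega,\omega'$ are the two oscillator characters, which satisfy $|\omega|^2=|\omega'|^2=\pi$ and $\overline\omega\in\{\omega,\omega'\}$. The first two lines are the oscillator (Weil) characters of the linear and unitary groups, and the last is the sum of their restrictions (see \cite{Ger} and \cite[Section 3]{GLT2}). In all cases, $\Theta$ is a real-valued faithful character, and
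\begin{equation}\label{ThetaFacts}
|\Theta|\leq2\pi,\qquad \Theta(1)\leq q^{2N},\qquad \pi\text{ is contained in }\Theta\text{ or in }\Theta^2 .
\end{equation}

\begin{definition}\label{LevelDefn}
The \emph{level} $\ell(\chi)$ of $\chi\in\widehat G$ is the least $\ell\geq0$ such that $\chi$ is a constituent of $\nu\Theta^\ell$ for some linear character $\nu$.
\end{definition}

This is the level of R.~Guralnick, M.~Larsen and P.~H.~Tiep \cite{GLT1,GLT2}. For symplectic groups in odd characteristic, it is the tensor rank of S.~Gurevich and R.~Howe \cite{GH}. In particular, every non-zero value of the eta correspondence $\eta^V_{W,B}$ of \cite{Kriz} has level at most $\dim W$.

The characters of level $0$ are the linear ones, and there are at most $q+1$ of them. We will also use the bound
\begin{equation}\label{ClassNumber}
|\widehat G|\leq28q^N\leq q^{2N}
\end{equation}
of J.~Fulman and Guralnick \cite{FG}.

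\begin{proposition}\label{DegreeProp}
If $G$ is a classical group and $\chi\in\widehat G$ has level $\ell$, then
$$q^{N\ell/10}\leq\chi(1)\leq q^{2N\ell}.$$
\end{proposition}

\begin{proof}
The upper bound follows from \eqref{ThetaFacts}. For the lower bound, we may assume $\ell\geq1$.

For $\GL_N(q)$ and $\GU_N(q)$, we have $\ell\leq N$, since $\Theta$ takes $N+1$ values and equals $\Theta(1)$ only at the identity. By \cite[Theorem 1.2]{GLT1}, $\chi(1)\geq\frac12q^{\ell(N-\ell)}$, and $\chi(1)>q^{N^2/4-2}$ if $\ell\geq N/2$. As $N\geq30$, this gives $\chi(1)\geq q^{N\ell/10+2}$. A character $\chi$ of $\SL_N(q)$ or $\SU_N(q)$ lies under an irreducible character of the larger group whose level is at least $\ell$ and whose degree is at most $q^2\chi(1)$. This settles type A.

In the other cases, put $k=\lfloor(\ell+2)/3\rfloor\geq\ell/3$. We use \cite[Theorem 1.5 and Lemma 3.4]{GLT2}. For $\Sp_N(q)$ with $q$ odd, these results give $\ell\leq N+1$ and $\chi(1)\geq q^{k(N-k-1)/2}$. For the remaining groups, they give $\ell\leq N/2+1$ and $\chi(1)\geq q^{k(N-2k-2)}$. In both cases, $\chi(1)\geq q^{k(N/3-1)}\geq q^{N\ell/10}$.
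\end{proof}

\subsection{Stackings}\label{StackSubsect}

Let $w=y_1^{\epsilon_1}\cdots y_L^{\epsilon_L}$ be a non-empty cyclically reduced word, with $\epsilon_j=\pm1$. Its \emph{cycle} is the graph with vertices $v_0,v_1,\dots,v_L=v_0$ whose $j$th edge joins $v_{j-1}$ to $v_j$ and has label $y_j$. If $\epsilon_j=1$, the edge is called \emph{positive} and is directed from $v_{j-1}$ to $v_j$. Otherwise it is called \emph{negative} and is directed the other way. We write $e^-$ and $e^+$ for the tail and the head of an edge $e$. Since $w$ is cyclically reduced, distinct edges with the same label have distinct tails and distinct heads.

\begin{definition}
A \emph{stacking} of words $w_1,\dots,w_s$ is a total order on the vertices of the disjoint union of their cycles such that
$$e^-<f^-\iff e^+<f^+$$
whenever $e$ and $f$ have the same label. A stacking totally orders the edges with each given label. We call the first of these edges \emph{lowest} and the last \emph{highest}. The stacking is \emph{good} if every cycle contains a lowest edge and a highest edge, not necessarily with the same label.
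\end{definition}

\begin{theorem}[Louder--Wilton \cite{LW}]\label{LWThm}
Every cyclically reduced non-power has a stacking.
\end{theorem}

A stacking of a single word is automatically good. We will use two ways of producing new stackings, both immediate from the definition.
\begin{enumerate}
\item[(S1)] Stackings of two words give a stacking of the pair, in which all vertices of the first word precede all vertices of the second.
\item[(S2)] Call a real function $\hgt$ on the vertices a \emph{height} if $\hgt(e^+)-\hgt(e^-)$ depends only on the label of $e$. Ordering the vertices by a height, and breaking ties by a stacking, gives a stacking.
\end{enumerate}

\subsection{Surface groups}

Let $g\geq2$. A \emph{standard presentation} of $\Gamma_g$ has generators $a,b,c_1,\dots,c_{2g-2}$ and the relator
$$R=[a,b]\,u,\qquad u=[c_1,c_2]\cdots[c_{2g-3},c_{2g-2}],$$
where $[a,b]=aba^{-1}b^{-1}$. Let $\kappa:\Gamma_g\to\Z$ be the exponent sum of $a$.

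\begin{lemma}\label{CurveLemma}
For every $1\neq\gamma\in\Gamma_g$, there is a standard presentation in which $\kappa(\gamma)=0$ and $\gamma$ is not conjugate into $\langle b,c_1,\dots,c_{2g-2}\rangle$.
\end{lemma}

\begin{proof}
Give the surface a hyperbolic metric. Every primitive homology class is represented by a non-separating simple closed curve \cite[Proposition 6.2]{FM}. Hence some such curve $\beta_0$ has algebraic intersection number $0$ with $\gamma$.

There is a pseudo-Anosov mapping class $f$ acting trivially on homology \cite[Corollary 14.3]{FM}. For large $n$, the curves $\beta_0$ and $\beta_1=f^n(\beta_0)$ have distance at least $3$ in the curve complex \cite[Proposition 4.6]{MM}. Their geodesic representatives therefore cut the surface into discs. The closed geodesic of $\gamma$ cannot lie in one of these discs, and $\beta_0,\beta_1$ cross each other. So it crosses one of the two curves transversally. Call this curve $\beta$. It is non-separating and homologous to $\beta_0$.

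Choose a standard presentation in which $b$ represents $\beta$. Then $\kappa$ is, up to sign, the algebraic intersection number with $\beta$, so $\kappa(\gamma)=0$. The subgroup $\langle b,c_1,\dots,c_{2g-2}\rangle$ is the fundamental group of the complement of $\beta$. Geodesics intersect minimally, so $\gamma$ is not conjugate into it.
\end{proof}

Now let $G$ be any finite group, and let $w$ be a word representing a conjugate of $\gamma$. The indicator function of $1\in G$ is $|G|^{-1}\sum_\rho\rho(1)\rho$, and Frobenius' formula gives $|\Hom(\Gamma_g,G)|=|G|^{2g-1}\zeta_G(2g-2)$. Hence
\begin{equation}\label{Frobenius}
\E_\gamma[\chi]=\frac1{\zeta_G(2g-2)}\sum_{\rho\in\widehat G}\rho(1)\,I(\rho,\chi),
\end{equation}
where $I(\rho,\chi)$ is the average of $\rho(R)\chi(w)$ over all $2g$-tuples of elements of $G$. Note that $\zeta_G(2g-2)\geq1$.

\section{The general statements}\label{StatementSect}

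The results of this section hold for arbitrary groups. Subsection \ref{StackedSubsect} states the basic estimate, and Subsections \ref{FreeSubsect} and \ref{SurfSubsect} specialize it to free groups and to surface groups.

\subsection{Stacked integrals}\label{StackedSubsect}

Let $G$ be a compact group, and fix a stacking of words $w_1,\dots,w_s$. Let $X_1,\dots,X_s$ be irreducible unitary representations of $G$, with characters $\chi_1,\dots,\chi_s$. We consider the integral
$$I=\int\chi_1(w_1)\cdots\chi_s(w_s),$$
in which the letters are replaced by independent Haar-distributed elements of $G$.

For an edge $e$ of the $i$th cycle, put $X_e=X_i$ if $e$ is positive and $X_e=\overline{X_i}$ if $e$ is negative, and put $d_e=\dim X_e$. For a letter $y$, put
$$D_y=\dim\Big(\bigotimes_{e\text{ labelled }y}X_e\Big)^G .$$
Call a real function $\lambda$ on the edges \emph{admissible} if, whenever $e_1<\dots<e_m$ are all the edges with a given label,
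\begin{equation}\label{Adm1}
\lambda(e_1)=\log d_{e_1},\qquad\lambda(e_m)=-\log d_{e_m},
\end{equation}
\begin{equation}\label{Adm2}
\sum_{i\leq j}\lambda(e_i)\leq\sum_{i>j}\log d_{e_i}\qquad(1\leq j\leq m).
\end{equation}
Writing $e_v,f_v$ for the edges meeting at a vertex $v$, put
$$\Var(\lambda)=\sum_v|\lambda(e_v)-\lambda(f_v)| .$$

\begin{theorem}\label{StackedThm}
The integral $I$ is a sum of $\prod_yD_y$ terms, each of which has absolute value at most $\exp(-\Var(\lambda)/4)$ for some admissible $\lambda$. In particular, if the stacking is good, then
\begin{equation}\label{GoodBound}
|I|\leq\frac{\prod_yD_y}{\chi_1(1)\cdots\chi_s(1)} .
\end{equation}
\end{theorem}

\subsection{Free groups}\label{FreeSubsect}

Applying \eqref{GoodBound} to the stacking of Theorem \ref{LWThm}, we obtain the following.

\begin{theorem}\label{FreeThm}
The inequality \eqref{IntroIneq} holds for every compact group, every irreducible character $\chi$, and every cyclically reduced non-power $w$.
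\end{theorem}

\subsection{Surface groups}\label{SurfSubsect}

For a word $w$ containing $y^{\pm1}$ exactly $L_y^\pm$ times, put
$$D_y(\rho,\chi)=\big\langle\rho\,\overline\rho\,\chi^{L_y^+}\overline\chi^{L_y^-},1\big\rangle .$$

\begin{theorem}\label{SurfThm}
Let $g\geq2$, and let $\gamma\in\Gamma_g$ be a non-power. There is a word $w$ in $2g$ letters, of length $L$ say, such that for every finite group $G$ and every $\chi\in\widehat G$,
$$\big|\E_\gamma[\chi]\big|\leq\frac1{\chi(1)}\bigg(\zeta_G(1/2)+\sum_{\rho(1)\leq\chi(1)^{2gL+2}}\ \prod_yD_y(\rho,\chi)\bigg).$$
\end{theorem}

Theorems \ref{StackedThm} and \ref{SurfThm} are proved in Section \ref{IntegralSect}, which does not depend on Section \ref{InterpolationSect}.

\section{Orbit counting and proof of the main theorem}\label{InterpolationSect}

In this section, $G$ is a classical group. In Subsection \ref{IntSubsect}, we bound the multiplicities appearing in Section \ref{StatementSect} independently of $N$. We deduce Theorem \ref{Main} in Subsection \ref{ProofSubsect}, and Corollary \ref{FixCor} in Subsection \ref{FixSubsect}.

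\subsection{Counting invariants}\label{IntSubsect}

Since $\omega\overline\omega=\pi$, the endomorphisms of a tensor product of $m$ oscillator representations may be identified with the invariant functions on $V^m$. In the interpolated category of \cite[Section 4]{Kriz}, these functions are replaced by formal combinations of the orbits which exist in large rank. We now count such orbits directly, for all types at once. (Similar orbit counts appear in \cite[Lemma 2.4]{GLT1} and \cite[Lemma 2.6]{GLT2}.)

Let $\widetilde G$ be the full isometry group of $V$, where the form is zero in the linear case and quadratic in the orthogonal case. Then $[\widetilde G:G]\leq q^2$. Let $\mathcal T_m$ be the set of pairs consisting of a subspace $U\subseteq K^m$ and a possibly degenerate form on $K^m/U$ of the same kind as the form on $V$. This set does not depend on $N$, and
$$|\mathcal T_m|\leq|K|^{2m^2}\leq q^{4m^2}.$$
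Each $T\in V^m=\Hom(K^m,V)$ has a \emph{type} in $\mathcal T_m$, given by its kernel and the pulled back form. By Witt's theorem, two tuples of the same type lie in the same $\widetilde G$-orbit. Therefore the specialization map
$$\C\mathcal T_m\longrightarrow\C[V^m]^{\widetilde G},$$
which sends a type to the indicator function of the tuples of that type, is surjective. Outside of the stable range it has a kernel, but surjectivity holds for all $m$ and $N$. Hence, for $m\geq1$,
\begin{equation}\label{Orbits}
\langle\pi^m,1\rangle\leq q^{4m^2+2}\leq q^{6m^2},\qquad
\langle|\Theta|^m,1\rangle\leq2^m\langle\pi^m,1\rangle\leq q^{7m^2}.
\end{equation}

\begin{proposition}\label{MultProp}
Let $G$ be a classical group.
\begin{enumerate}
\item If $\psi_1,\dots,\psi_k\in\widehat G$ have levels adding up to $m$, then
$$\langle\psi_1\cdots\psi_k,1\rangle\leq q^{7m^2}.$$
\item For $j\geq1$, there are at most $q^{30j^2}$ irreducible characters of level $j$.
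\item We have $\zeta_G(1/2)\leq q^{C_0}$ for an absolute constant $C_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The product $\psi_1\cdots\psi_k$ is contained in $\nu\Theta^m$ for a linear character $\nu$, and $\langle\nu\Theta^m,1\rangle\leq\langle|\Theta|^m,1\rangle$. This proves (1).

The character $\Theta^j$ has at most $\langle\Theta^j,\Theta^j\rangle\leq q^{28j^2}$ distinct constituents, and there are at most $q^2$ linear characters. This proves (2).

By (2) and \eqref{ClassNumber}, the number of characters of level $j\geq1$ is at most the geometric mean of $q^{30j^2}$ and $q^{2N}$, which is $q^{j\sqrt{60N}}$. Proposition \ref{DegreeProp} now gives
$$\zeta_G(1/2)\leq q^2+\sum_{j\geq1}q^{j(\sqrt{60N}-N/20)}.$$
This is at most $q^2+1$ when $N$ exceeds an absolute constant $N_0$. For $N\leq N_0$, we have $\zeta_G(1/2)\leq|\widehat G|\leq q^{2N_0}$.
\end{proof}

\subsection{The proof of Theorem \ref{Main}}\label{ProofSubsect}

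Put $\ell=\ell(\chi)$. Since $\Theta$ is real, $\overline\chi$ also has level $\ell$. Both parts are trivial if $\ell=0$, so assume $\ell\geq1$.

Suppose first that $\Gamma$ is free. We may replace $\gamma$ by a cyclically reduced conjugate, of length $L=\sum_yL_y$, where $L_y=L_y^++L_y^-$. Theorem \ref{FreeThm} and Proposition \ref{MultProp}(1) give
$$\chi(1)\,\big|\E_\gamma[\chi]\big|\leq\prod_yq^{7L_y^2\ell^2}\leq q^{7L^2\ell^2}.$$

Now suppose $\Gamma=\Gamma_g$, and apply Theorem \ref{SurfThm}. If $\rho(1)\leq\chi(1)^{2gL+2}$, then Proposition \ref{DegreeProp} gives $\ell(\rho)\leq A\ell$, where $A=40(gL+1)$. By Proposition \ref{MultProp}, there are at most $(A\ell+1)q^{30A^2\ell^2}$ such $\rho$, and each satisfies $D_y(\rho,\chi)\leq q^{7(2A+L)^2\ell^2}$. Therefore
$$\chi(1)\,\big|\E_\gamma[\chi]\big|\leq q^{C_0}+(A\ell+1)\,q^{(30A^2+14g(2A+L)^2)\ell^2}\leq q^{C\ell^2}$$
for a constant $C$ depending only on $g$ and $L$. This proves part (1).

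For part (2), suppose $\chi(1)\leq|G|^\delta\leq q^{2\delta N^2}$. Proposition \ref{DegreeProp} gives $\ell\leq20\delta N$, and then
$$q^{C\ell^2}\leq\chi(1)^{10C\ell/N}\leq\chi(1)^{200C\delta}.$$
It suffices to take $\delta=\varepsilon/(200C)$. \qed

\vspace{2mm}

\noindent{\bf Example:} Let $\gamma=[a,b]$. In a free group, $\E_\gamma[\chi]=1/\chi(1)$ by Frobenius' formula. In $\Gamma_g$, the same formula, applied to $[a,b]$ and to $u$, gives
$$\E_\gamma[\chi]=\frac1{\zeta_G(2g-2)}\sum_{\rho,\sigma\in\widehat G}\frac{\langle\chi\rho,\sigma\rangle}{\rho(1)\,\sigma(1)^{2g-3}}\geq\frac{q^{-C_0}}{\chi(1)},$$
where we have kept only the term $\rho=\overline\chi$, $\sigma=1$. So the exponent in Theorem \ref{Main} is optimal in both cases.

\subsection{Fixed vectors}\label{FixSubsect}

For $h\in\GL_m(K)$ and $z\in G$, put
$$F_h(z)=\#\{T\in\Hom(K^m,V):zT=Th\}.$$
For $G=\GL_N(q)$, this is the oscillator character of the dual pair $(\GL_N,\GL_m)$ at $(z,h)$. For $h=1$, it is $\pi(z)^m$.

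\begin{proposition}\label{FixProp}
Let $\Gamma$ be as in Theorem \ref{Main}, let $\gamma_0\in\Gamma$ be a non-power, and let $m,n\geq1$. There is a constant $C'$ such that for every classical group $G$ and every $h\in\GL_m(K)$,
$$\Big|\,\E\big[F_h(\varphi(\gamma_0^n))\big]-\frac1{|G|}\sum_{z\in G}F_h(z^n)\Big|\leq q^{C'-N/10}.$$
\end{proposition}

\begin{proof}
Since $F_h\leq q^{2mN}$, we may assume $N>2mn$ after enlarging $C'$. Consider the representation $\C[\Hom(K^m,V)]^{\otimes n}$, whose character is $\pi^{mn}$. Let $P$ be the operator which applies $T\mapsto Th^{-1}$ to the first factor and then permutes the factors cyclically. It is unitary, it commutes with $G$, and the trace of $Pz$ is $F_h(z^n)$. Hence
$$F_h(z^n)=\sum_\chi\alpha_\chi\chi(z),\qquad|\alpha_\chi|\leq\langle\pi^{mn},\chi\rangle .$$
The coefficient $\alpha_1$ is the average in the statement. By \eqref{ThetaFacts} and \eqref{Orbits}, only characters of level at most $2mn$ occur, and
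$$\sum_\chi|\alpha_\chi|\leq\langle\pi^{2mn},1\rangle\leq q^{24m^2n^2}.$$

No non-trivial linear character occurs. Indeed, such characters exist only for $\GL_N(q)$ and $\GU_N(q)$, where they factor through the determinant. As $N>2mn$, the stabilizer of any $mn$ vectors contains elements of every possible determinant.

All the remaining characters have degree at least $q^{N/10}$, so the claim follows from Theorem \ref{Main}(1) applied to $\gamma_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FixCor}]
Let $p$ be a monic divisor of $x^n-1$, of degree $k\leq N$. We count the pairs $(z,v)\in G\times V$ such that $v$ has minimal polynomial $p$ under $z$. Such a pair consists of an independent tuple $(v,zv,\dots,z^{k-1}v)$ and an element of a prescribed coset of its stabilizer. So there are exactly $|G|$ pairs. The first claim now follows from Proposition \ref{FixProp} with $m=1$ and $h=1$.

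Let $n=1$. By Proposition \ref{FixProp}, the $m$th moment of $\pi(\varphi(\gamma))$ tends to the same limit as for a uniform element of $G$. This limit is the number $M_m=O(q^{m^2/4})$ of subspaces of $\F_q^m$. Both sequences of laws are therefore tight, and all their limit points are laws on $\{1,q,q^2,\dots\}$ with moments $M_m$.

There is only one such law. Indeed, the entire function
$$\prod_{i\geq0,\ i\neq j}(1-q^{-i}x)$$
vanishes at every power of $q$ except $q^j$, and its $m$th Taylor coefficient is $O(q^{-m(m-1)/2})$. It can thus be integrated term by term, which expresses the mass of $q^j$ through the $M_m$. Finally, the limit for a uniform element is the stated one, by a theorem of Rudvalis and Shinoda (see \cite{FS}).
\end{proof}

\section{Estimating the stacked integrals}\label{IntegralSect}

It remains to prove the statements of Section \ref{StatementSect}. We prove Theorem \ref{StackedThm} in Subsection \ref{SweepSubsect}. In Subsection \ref{GoodSubsect}, we construct a good stacking of the surface relator together with a representative of $\gamma$. We use it in Subsection \ref{SurfProofSubsect} to prove Theorem \ref{SurfThm}.

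\subsection{The proof of Theorem \ref{StackedThm}}\label{SweepSubsect}

Choose an orthonormal basis of each $X_i$, and realize $\overline{X_i}$ by the entrywise conjugate matrices.

\vspace{2mm}

\noindent{\bf Step 1: Integration.} Let $z_y\in G$ be the element substituted for the letter $y$. Expanding the traces and using unitarity, we have
$$\chi_1(w_1)\cdots\chi_s(w_s)=\sum_{\mathbf i}\ \prod_y\ \prod_{e\text{ labelled }y}X_e(z_y)_{\mathbf i(e^-),\mathbf i(e^+)},$$
where $\mathbf i$ assigns to each vertex a basis index of the representation on its cycle. Let $e_1<\dots<e_m$ be the edges labelled $y$. The integral of $X_{e_1}(z)\otimes\dots\otimes X_{e_m}(z)$ over $z\in G$ is the orthogonal projection $\sum_\xi\xi\xi^*$, where $\xi$ runs over an orthonormal basis of the invariants. Hence $I$ is the sum, over the $\prod_yD_y$ choices of one basis vector $\xi_y$ for each letter, of the terms
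\begin{equation}\label{Term}
\sum_{\mathbf i}\prod_y\xi_y\big(\mathbf i(e_1^-),\dots,\mathbf i(e_m^-)\big)\ \overline{\xi_y\big(\mathbf i(e_1^+),\dots,\mathbf i(e_m^+)\big)}.
\end{equation}

\vspace{2mm}

\noindent{\bf Step 2: The choice of basis.} Fix a letter $y$. We decompose $X_{e_1}\otimes\dots\otimes X_{e_j}$ orthogonally into irreducibles by induction on $j$: each summand obtained at stage $j-1$ is tensored with $X_{e_j}$ and decomposed again. The trivial summands at stage $m$ give an orthonormal basis of the invariants. Each vector $\xi$ of this basis comes from a chain of irreducible representations
$$Y_0=\C,\quad Y_1,\quad\dots,\quad Y_{m-1},\quad Y_m=\C$$
and isometric intertwiners $\iota_j:Y_j\to Y_{j-1}\otimes X_{e_j}$. Let $A_{e_j}^i:Y_j\to Y_{j-1}$ be the component of $\iota_j$ along the $i$th basis vector of $X_{e_j}$. Then the coordinates of $\xi$ are
\begin{equation}\label{Chain}
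\xi(i_1,\dots,i_m)=A_{e_1}^{i_1}A_{e_2}^{i_2}\cdots A_{e_m}^{i_m}.
\end{equation}

Define
$$\lambda(e_j)=\log\dim Y_j-\log\dim Y_{j-1}.$$
Since $Y_1\cong X_{e_1}$ and $Y_{m-1}\cong\overline{X_{e_m}}$, condition \eqref{Adm1} holds. Since $\overline{Y_j}$ is contained in $X_{e_{j+1}}\otimes\dots\otimes X_{e_m}$, so does \eqref{Adm2}. Thus each term \eqref{Term} determines an admissible $\lambda$. The values of $\lambda$ add up to $0$ over the edges with each label.

For $e=e_j$, we claim that
\begin{equation}\label{TwoSums}
\sum_i(A_e^i)^*A_e^i=1_{Y_j},\qquad\sum_iA_e^i(A_e^i)^*=\exp(\lambda(e))\cdot1_{Y_{j-1}}.
\end{equation}
The first identity says that $\iota_j$ is an isometry. The second sum is the partial trace over $X_e$ of the projection $\iota_j\iota_j^*$, so it commutes with $G$. By Schur's lemma it is a scalar, and its trace is $\dim Y_j$. This proves the claim.

Choosing orthonormal bases of the $Y_j$, we may form the entrywise conjugates $\overline{A^i_e}$. They also satisfy \eqref{TwoSums}, and they express $\overline\xi$ as in \eqref{Chain}.

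\vspace{2mm}

\noindent{\bf Step 3: Multiplying in the order of the stacking.} Fix a term \eqref{Term}. For each letter, it contains two matrix products of the form \eqref{Chain}, which we call \emph{tracks}. On the tail track, the factor $A_e^{\mathbf i(e^-)}$ is attached to the vertex $e^-$. On the head track, the factor $\overline{A_e^{\mathbf i(e^+)}}$ is attached to the vertex $e^+$. Every vertex has exactly two factors attached to it, and these lie on different tracks because the words are cyclically reduced. By the definition of a stacking, the factors of each track appear in the same order as their vertices.

List all the vertices as $v_1<\dots<v_n$. For $0\leq p\leq n$, let $H_p$ be the tensor product, over all tracks, of the space $Y_j$ of that track, where $j$ is the number of its factors attached to $v_1,\dots,v_p$. Then $H_0=H_n=\C$. Let $B^i$ and $B'^{\,i}$ be the two factors attached to $v_p$ when $\mathbf i(v_p)=i$, belonging to the edges $e_{v_p}$ and $f_{v_p}$. Put
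$$S_p=\sum_iB^i\otimes B'^{\,i}\otimes1:H_p\longrightarrow H_{p-1},$$
where $1$ denotes the identity on all other tracks. Expanding the product shows that the term \eqref{Term} equals $S_1S_2\cdots S_n$.

\vspace{2mm}

\noindent{\bf Step 4: The norms.} The operator $\sum_iB^i\otimes B'^{\,i}$ is the product of the row with entries $B^i\otimes1$ and the column with entries $1\otimes B'^{\,i}$. By \eqref{TwoSums}, it follows that
$$\|S_p\|\leq\Big\|\sum_iB^i(B^i)^*\Big\|^{1/2}\Big\|\sum_i(B'^{\,i})^*B'^{\,i}\Big\|^{1/2}=\exp\big(\lambda(e_{v_p})/2\big).$$
Exchanging the two tracks gives the same bound with $f_{v_p}$ in place of $e_{v_p}$. Hence the absolute value of \eqref{Term} is at most
$$\exp\Big(\frac12\sum_v\min\big(\lambda(e_v),\lambda(f_v)\big)\Big)
=\exp\Big(\frac14\sum_v\big(\lambda(e_v)+\lambda(f_v)\big)-\frac14\Var(\lambda)\Big).$$
Every edge has two ends, so the last sum over $v$ equals $2\sum_e\lambda(e)=0$. This proves the first assertion.

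If the stacking is good, then by \eqref{Adm1} the function $\lambda$ takes both values $\pm\log\chi_i(1)$ on the $i$th cycle. Going once around that cycle therefore contributes at least $4\log\chi_i(1)$ to $\Var(\lambda)$. This gives \eqref{GoodBound}. \qed

\subsection{A good stacking for a curve on a surface}\label{GoodSubsect}

We begin with a stacking of $R$ alone. Give each vertex of its cycle the height equal to the total exponent sum of the preceding letters. In each commutator, the tails of the four edges have heights $0,1,1,0$. So the two edges with any given label are at different heights, and every total order refining the height is a stacking. In this stacking, the four edges of each commutator are
\begin{equation}\label{Pattern}
\text{lowest},\quad\text{highest},\quad\text{highest},\quad\text{lowest}.
\end{equation}

The next argument uses the infinite cyclic cover of the surface. This device goes back to the work of J.~Hempel \cite{Hem} and J.~Howie \cite{How} on one-relator quotients of surface groups.

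\begin{proposition}\label{GoodProp}
Let $g\geq2$, and let $\gamma\in\Gamma_g$ be a non-power. There are a standard presentation and a cyclically reduced non-power $w$, representing a conjugate of $\gamma$, such that the pair $R,w$ has a good stacking.
\end{proposition}

\begin{proof}
Take the presentation given by Lemma \ref{CurveLemma}. Write
$$b_j=a^jba^{-j},\qquad c_{i,j}=a^jc_ia^{-j},\qquad u_j=a^jua^{-j}.$$
The relation $R=1$ gives $b_{j+1}=u_j^{-1}b_j$ in $\Gamma_g$. Hence, for $m\leq n$, the subgroup
$$H_{m,n}=\langle\,b_t,\ c_{i,j}\ :\ 1\le i\le 2g-2,\ m\leq j\leq n\,\rangle$$
is the same for all $t$ with $m\leq t\leq n+1$. The union of these subgroups is $\ker\kappa$, which contains $\gamma$.

Choose $m\leq n$ with $n-m$ minimal such that $\gamma$ is conjugate into $H_{m,n}$. After conjugating by a power of $a$, we may assume $n=0$. Then $m<0$ by Lemma \ref{CurveLemma}. Represent a conjugate of $\gamma$ by a cyclically reduced word $w'$ in the symbols $b_0$ and $c_{i,j}$, for $m\leq j\leq0$.

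Some symbol $c_{i,0}$ occurs in $w'$, since otherwise $\gamma$ would be conjugate into $H_{m,-1}$. Some symbol $c_{i',m}$ occurs as well, since otherwise $\gamma$ would be conjugate into $H_{m+1,0}$.

Write the $p$th symbol of $w'$ as $a^{j_p}y_p^{\epsilon_p}a^{-j_p}$, for $1\le p\le k$, where $y_p$ is $b$ or one of the letters $c_1,\dots,c_{2g-2}$. Put
$$w=y_1^{\epsilon_1}a^{j_2-j_1}\,y_2^{\epsilon_2}a^{j_3-j_2}\cdots y_k^{\epsilon_k}a^{j_1-j_k}.$$
This word is cyclically reduced because $w'$ is. It represents a conjugate of $\gamma$, so it is a non-power. By Theorem \ref{LWThm} and (S1), the pair $R,w$ has a stacking.

We now define a height which increases by $1$ along each edge labelled $a$ and is constant along all other edges. On the cycle of $w$, we place the edge of $y_p$ at height $j_p$. On the cycle of $R$, we start at height $-1/2$. The two edges of $R$ labelled $b$ then have heights $1/2$ and $-1/2$, and all its edges labelled by one of $c_1,\dots,c_{2g-2}$ have height $-1/2$.

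Consider the stacking obtained from this height by (S2). All edges of $w$ labelled $b$ have height $0$, so the lowest and highest edges labelled $b$ belong to $R$. The cycle of $w$ has an edge labelled $c_i$ at height $0$, so it contains the highest edge with that label. It has an edge labelled $c_{i'}$ at height $m\leq-1$, so it contains the lowest edge with that label. The stacking is therefore good.
\end{proof}

\subsection{The proof of Theorem \ref{SurfThm}}\label{SurfProofSubsect}

Take the presentation and the word $w$ of Proposition \ref{GoodProp}, and let $L$ be the length of $w$. We estimate $I(\rho,\chi)$ in two ways. Each letter occurs in $R$ once with each sign, so in both cases the numbers $D_y$ of Theorem \ref{StackedThm} are the numbers $D_y(\rho,\chi)$.

First, the good stacking and \eqref{GoodBound} give
\begin{equation}\label{First}
\rho(1)\,|I(\rho,\chi)|\leq\frac1{\chi(1)}\prod_yD_y(\rho,\chi).
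\end{equation}

Second, use (S1) to place the stacking \eqref{Pattern} of $R$ below a stacking of $w$. For each letter, the first two edges $e_1<e_2$ then belong to $R$, and the at most $L$ others belong to $w$. By \eqref{Adm1} and \eqref{Adm2}, any admissible $\lambda$ satisfies
$$\lambda(e_1)=\log\rho(1),\qquad\lambda(e_2)\leq L\log\chi(1)-\log\rho(1).$$
By \eqref{Pattern}, there are $2g$ vertices of $R$ at which an edge of the first kind meets an edge of the second kind. Hence
$$\Var(\lambda)\geq2g\big(2\log\rho(1)-L\log\chi(1)\big).$$
For any character $\psi$, we have $\langle\rho\psi,\rho\rangle\leq\psi(1)$ by comparing degrees. It follows that $\prod_yD_y(\rho,\chi)\leq\chi(1)^L$. Since $g\geq2$, Theorem \ref{StackedThm} gives
$$\rho(1)\,|I(\rho,\chi)|\leq\chi(1)^{L+gL/2}\rho(1)^{1-g}\leq\chi(1)^{gL}\rho(1)^{-1}.$$
In particular,
\begin{equation}\label{Second}
\rho(1)\,|I(\rho,\chi)|\leq\frac{\rho(1)^{-1/2}}{\chi(1)}\qquad\text{if }\rho(1)>\chi(1)^{2gL+2}.
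\end{equation}
The theorem follows from \eqref{Frobenius}, using \eqref{Second} where it applies and \eqref{First} for all other $\rho$. \qed

\appendix
\section{Dictionary with the notation of D. Puder and Y. Shomroni}\label{Dictionary}

In \cite{PS}, a stable irreducible character of $\GL_\bullet(q)$ is a sequence $\chi=(\chi_N)$ of irreducible characters of the groups $\GL_N(q)$. Its terms occur in a fixed power of $\pi$, so they have bounded level. For a word $w$, the number $\beta(w,\chi)$ is defined by the condition that $\E_w[\chi_N]$ has order $\chi_N(1)^{-\beta(w,\chi)}$. In this notation, Theorem \ref{Main} gives
$$\inf_{\chi\neq1}\beta(w,\chi)\geq1$$
for every non-power $w$. This is the gap predicted by the conjecture of \cite{PS} together with the theorem of \cite{ST}.

Suppose that $w$ is a non-primitive non-power in two letters. It is shown in \cite{EPS} that
$$\E_w[\pi]=2+cq^{-N}+O(q^{-2N})$$
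with $c>0$. Now $\pi-2$ is a sum of $q-1$ stable irreducible characters whose degrees have order $q^N$. Hence the infimum above is attained and equals $1$.

Finally, we compare Theorem \ref{SurfThm} with the results of \cite{MP,Cas2} on symmetric groups. A stable irreducible character $\chi$ of $S_N$ occurs in a fixed power of the permutation character $\fix$, and $\langle\fix^m,1\rangle$ is at most the $m$th Bell number for every $N$. By \cite[Theorem 1.1 and Proposition 2.5]{LS04}, $\zeta_{S_N}(1/2)$ is bounded, and an irreducible character of degree at most $N^A$ occurs, up to the sign character, in a power of $\fix$ bounded in terms of $A$. The sum in Theorem \ref{SurfThm} thus has a bounded number of bounded terms. So $\E_\gamma[\chi]=O(1/\chi(1))$ for every non-power $\gamma\in\Gamma_g$. The estimate of \cite{MP} quoted in the introduction is the case $\chi=\fix-1$.

\end{document}
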